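\documentclass[a4paper,12pt]{article}

\title{Laws in groups of diffeomorphisms of the interval and the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\begin{document}

\maketitle

\begin{abstract}
We show that a group of $C^2$ diffeomorphisms of the compact interval or of the circle that satisfies a law is solvable, with derived length bounded linearly in the length of the law. This fails in class $C^1$: there is a two-generated group of $C^1$ diffeomorphisms of the interval that satisfies a law and is not virtually solvable. In particular, the question of Navas whether left-orderable groups with a law are virtually solvable has a negative answer.
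\end{abstract}

%--------------------------------
\section{Introduction}

A \emph{law} of a group $G$ is a non-trivial reduced word $w$ that evaluates to the identity under every substitution of elements of $G$ for its variables. Virtually solvable groups satisfy laws, and non-abelian free groups do not. So, by the Tits alternative, a finitely generated linear group satisfies a law exactly when it is virtually solvable.

The Tits alternative fails for diffeomorphisms of the interval, even in class $C^\infty$. Thompson's group $F$ acts smoothly \cite{GS}, is not virtually solvable, and has no non-abelian free subgroup \cite{BS}. However, $F$ satisfies no law \cite{BS,abert}, so a weaker alternative could still hold. Navas \cite{navas laws} discusses it as a substitute for the Tits alternative in dimension one, starting from the following problem.

\vspace{0.3cm}

\noindent{\bf Question:} {\em Must a group of order-preserving homeomorphisms of the interval (or a left-orderable group) that satisfies a law be virtually solvable?}

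\vspace{0.3cm}

\noindent He expected a negative answer for homeomorphisms. We show that the answer depends on the regularity of the action.

\vspace{0.3cm}

\noindent{\bf Theorem A:} {\em Let $G$ be a group satisfying a law of length $L$. If $G\subseteq\Diff^2_+([0,1])$, then $G$ is solvable of derived length at most $L$. If $G\subseteq \Diff^2(S^1)$, then $G$ is solvable of derived length at most $L+2$.}

\vspace{0.3cm}

\noindent{\bf Theorem B:} {\em There is a two-generated subgroup of $\Diff^1_+([0,1])$ that is not virtually solvable and satisfies the law $\big[[x_1,x_2]^4,[x_3,x_4]^4\big]$.}

\vspace{0.3cm}

Theorem A does not assume finite generation. The group in Theorem B is left-orderable, as is every group of order-preserving homeomorphisms of the interval. We do not settle the intermediate classes $C^{1+\alpha}$, $0<\alpha<1$.

\begin{rem}
Earlier results concern particular laws. Plante and Thurston \cite{PT} proved that nilpotent subgroups of $\Diff^2_+([0,1])$ are abelian. Navas described the solvable subgroups \cite{navas solv}, and proved that finitely generated subgroups of $\Diff^{1+\alpha}_+([0,1])$ without free subsemigroups are virtually nilpotent \cite{navas growth}. Brum, Matte Bon, Rivas and Triestino \cite{BMRT} proved that $C^1$ actions of finitely generated solvable groups on a closed interval, without interior global fixed points, are semi-conjugate to affine actions. For analytic actions, the local flows of Nakai \cite{nakai} and Rebelo \cite{rebelo} give strong information on non-solvable groups, and we use a simple version of these flows. Solvable subgroups of $\Diff^\infty_+([0,1])$ can have any derived length (see \cite{navas solv}), so the bound in Theorem A has to depend on the law.
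\end{rem}

The proof of Theorem A is organized around an idea of Guelman and Rivas \cite{GR}. They play a fixed-point-free element against a normal subgroup that has no global fixed point, and obtain \emph{crossed elements}, a notion due to Beklaryan. These are two maps that push an interval towards its opposite ends, and suitable powers of them generate a free semigroup. In \cite{GR} this contradicts a growth hypothesis. A law does not forbid crossings, as the affine group shows, so we use them in a different way. The law provides an element that is fixed-point-free near an end of the interval and dominates the commutator subgroup there. If the commutator subgroup has no global fixed point, the argument of \cite{GR} gives a crossing, and hence a hyperbolic fixed point whose basin reaches that end. At this point either the action is projective, or the law can be shortened.

\subsection{Shortening a law}

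We write $G'$ and $G''$ for the first two derived subgroups of $G$. An \emph{orbital} of a group of order-preserving homeomorphisms of $[0,1]$ is a component of the complement of its set of global fixed points. Every orbit in an orbital accumulates at both of its ends.

\begin{defi}
Let $w$ be a non-trivial reduced word of length $L$ in the variables $x,y_1,\dots,y_r$, in which $x$ occurs and has exponent sum zero. The kernel of the exponent sum in $x$ is free on the elements $y_{i,n}=x^ny_ix^{-n}$, $n\in\Z$. We denote by $w^\flat$ the reduced word in the $y_{i,n}$ that represents $w$.
\end{defi}

This is Magnus rewriting. The word $w^\flat$ is non-trivial and has length at most $L-2$.

\begin{lem}\label{lem short}
Let $t$ be an order-preserving homeomorphism of an open interval $I$, and let $K$ be a group of such homeomorphisms. Suppose that for each $k\in K$ we have $t^{-n}kt^n\to\id$ uniformly on compact sets as $|n|\to\infty$. If $\langle t,K\rangle$ satisfies $w$, then $K$ satisfies $w^\flat$.
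\end{lem}

\begin{proof}
Choose $M$ so that $w^\flat$ involves only variables $y_{i,n}$ with $|n|\le M$, and take any elements $k_{i,n}\in K$. Substitute
$$x=t^N,\qquad y_i=\prod_{n=-M}^M t^{-nN}k_{i,n}t^{nN}.$$
For $|m|\le M$, the element $x^my_ix^{-m}$ is the product of the $t^{(m-n)N}k_{i,n}t^{-(m-n)N}$. It tends to $k_{i,m}$ as $N\to\infty$. Since $\mathrm{Homeo}_+(I)$ is a topological group for the compact-open topology, $w^\flat(k_{i,n})$ is the limit of $w(x,y_1,\dots,y_r)=\id$.
\end{proof}

The hypothesis of this lemma will come from the following form of Kopell's lemma \cite{kopell}. The proof is the classical distortion argument (see \cite{navas}).

\begin{lem}\label{lem kopell}
Let $t,u\in\Diff^2_+([0,1])$. Suppose that $t$ fixes $c$ and $b$, that $t>\id$ on $(c,b)$, and that $u(b)=b$. Suppose also that for each $k\in\Z$ we have $u^k\le t$ on some left neighborhood of $b$. Then $v_n=t^{-n}ut^n$ tends to the identity in the $C^1$ topology on compact subsets of $(c,b)$ as $n\to+\infty$. The symmetric statement holds at a left endpoint.
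\end{lem}

\begin{proof}
Using $k$ and $-k$ we get $t^{-1}\le u^k\le t$ near $b$. Hence $u'(b)^k\ge t'(b)$ for all $k$, so $u'(b)=1$.

Fix $x_0\in(c,b)$ and put $\Psi_n(x)=(t^n(x)-t^n(x_0))/(t^n)'(x_0)$. Then
$$\log\Psi_n'(x)=\sum_{j<n}\big(\log t'(t^j(x))-\log t'(t^j(x_0))\big).$$
The function $\log t'$ is Lipschitz, and $\sum_j|t^j(A)|<\infty$ for each compact interval $A\subset(c,b)$. So $\Psi_n$ converges, in the $C^1$ topology on compact sets, to a diffeomorphism $\Psi$ from $(c,b)$ onto an interval. Moreover,
\begin{equation}\label{eq der}
(\Psi_n\circ v_n)'(x)=u'(t^n(x))\,\Psi_n'(x),
\end{equation}
and $u'(t^n(x))\to1$. Setting $e_n=\Psi_n(v_n(x_0))$, we obtain $\Psi_n\circ v_n-\Psi_n-e_n\to0$ uniformly on compact sets.

Fix $k\ge1$ and let $A=[t^{-1}(x_0),t(x_0)]$. For large $n$, the points $v_n^j(x_0)$ with $0\le j\le k$ lie in $A$. Therefore $\Psi_n(v_n^k(x_0))=ke_n+o(1)$, and $\limsup|e_n|\le|\Psi(A)|/k$. As $k$ is arbitrary, $e_n\to0$. Since $t^{-1}\le v_n\le t$ on each compact set for large $n$, it follows that $v_n\to\id$ uniformly on compact sets. Then (\ref{eq der}) gives $v_n'\to1$.
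\end{proof}

%---------------------------------
\section{Proof of Theorem A}

We first prove two propositions. The first is topological and supplies the dominant element. The second treats non-discrete actions.

\begin{defi}
Let $J=(a,b)$ be an orbital of $G$. An element $t\in G$ is \emph{dominant at $b$} if each $u\in G'$ satisfies $u<t$ on some left neighborhood of $b$. It is \emph{dominant at $a$} if each $u\in G'$ satisfies $t<u$ on some right neighborhood of $a$.
\end{defi}

If $t$ is dominant at an end, then so are its conjugates and all elements of $G't^m$, $m\ge1$.

\begin{prop}\label{prop dominant}
Let $G$ be a finitely generated group of order-preserving homeomorphisms of $[0,1]$ that satisfies a law, and let $J=(a,b)$ be an orbital of $G$. Then $G$ has an element dominant at $b$, and an element dominant at $a$.
\end{prop}

\begin{proof}
We treat the end $b$, in three steps.

\vspace{0.2cm}
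\noindent\emph{Step 1. Let $H$ be a finitely generated subgroup of $G$. Let $C_1,\dots,C_r$ be compact intervals, each contained in an orbital of $H$. Then some $h\in H$ satisfies $h^j(C_i)\cap C_i=\emptyset$ for all $i$ and all $j\ne0$.}

Let $\mu$ be the uniform measure on a finite symmetric generating set of $H$. As observed in \cite{DKNP}, an orbital $I$ carries no non-zero finite $\mu$-stationary measure $\nu$. Indeed, by symmetry the function $\Phi(y)=\nu(\{z\in I:z\le y\})$ satisfies $\Phi(y)=\sum_g\mu(g)\Phi(g(y))$. Together with stationarity, this gives
$$\int\sum_g\mu(g)\big(\Phi(g(y))-\Phi(y)\big)^2\,d\nu(y)=0.$$
Since $H$ preserves the class of $\nu$, the function $\Phi$ is constant on the orbit of $\nu$-almost every point. This is impossible, because $\Phi$ has different limits at the two ends of $I$.

Let $h_n$ be the random walk with law $\mu$, let $I$ be the orbital containing $C_i$, and let $x_i=\min C_i$. A weak limit of Ces\`aro means of the distributions of $h_n(x_i)$ is stationary, so it gives no mass to $I$. Thus the probability that $h_n(x_i)\in C_i$ tends to zero in the Ces\`aro sense. The same holds for $h_n^{-1}$, which has the same distribution as $h_n$. If $h(C_i)$ meets $C_i$, then $h(x_i)\in C_i$ or $h^{-1}(x_i)\in C_i$. Hence some $h\in H$ moves every $C_i$ off itself. By monotonicity, so do its non-zero powers.

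\vspace{0.2cm}
\noindent\emph{Step 2. Let $H_1,H_2$ be finitely generated subgroups of $G$ such that $\Fix(H_1)\cap J$ and $\Fix(H_2)\cap J$ accumulate at $b$. Then their intersection accumulates at $b$.}

Suppose that the two sets are disjoint on $[z,b)$. Every free group of finite rank embeds in the free group of rank two, so $G$ satisfies a law $v$ in two variables. Say that $v$ is a product of $\ell$ non-zero powers of the two variables, taken alternately. Choose points $z<z_0<z_1<\dots<z_{2\ell+1}<b$, fixed alternately by $H_1$ and by $H_2$, and put $R=[z_0,z_{2\ell+1}]$. Choose relatively open neighborhoods $U_i$ of $\Fix(H_i)\cap R$ in $R$ with disjoint closures. Choose $x\in(z_\ell,z_{\ell+1})$ outside $U_1\cup U_2$.

The compact set $R\setminus U_i$ meets finitely many orbitals of $H_i$, and its part in each of them lies in a compact subinterval. By Step 1 there is $h_i\in H_i$ such that
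$$h_i^j(R\setminus U_i)\cap R\subseteq U_i\qquad\text{for all } j\neq0.$$
An element of $H_1$ or $H_2$ moves a point past at most one of the $z_k$. So the successive images of $x$ under the $\ell$ factors of $v(h_1,h_2)$ stay in $R$, and they lie alternately in $U_1$ and $U_2$. Thus $v(h_1,h_2)(x)\ne x$, a contradiction.

\vspace{0.2cm}
\noindent\emph{Step 3.} Let $N$ be the set of elements of $G$ whose fixed points in $J$ accumulate at $b$. By Step 2 and induction, any finite subset of $N$ has common fixed points in $J$ accumulating at $b$. So $N$ is a normal subgroup, and $N\ne G$ because $G$ is finitely generated.

Let $P$ be the set of $g\in G$ with $g>\id$ near $b$. It is a conjugation-invariant semigroup, and $G=P\sqcup N\sqcup P^{-1}$. If $g\in P$ and $n\in N$, then $gn\notin N$, and evaluating at fixed points of $n$ shows that $gn\in P$. Hence $P$ defines a bi-invariant order on the non-trivial finitely generated group $G/N$.

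Let $M/N$ be the largest proper convex subgroup of $G/N$. It exists by finite generation, and it is normal because it is unique. The quotient $G/M$ is Archimedean, so it is abelian by H\"older's theorem (see \cite{navas}). Take $t\in P\setminus M$. For $u\in G'\subseteq M$ we have $u^{-1}t\in P$, so $u<t$ near $b$.
\end{proof}

The next proposition combines the local flows of \cite{nakai,rebelo} with an infinitesimal version of Ab\'ert's argument \cite{abert}, in which the trajectory of a point along a word is made injective one letter at a time.

\begin{prop}\label{prop flow}
Let $G\subseteq\Diff^2_+([0,1])$ satisfy a law, and let $J=(a,b)$ be an orbital of $G$. Suppose that $h\in G$ has a fixed point $p\in J$ with $h'(p)<1$, whose basin of attraction is an interval $B=(q,b)$. Suppose that there are elements $v_n\in G$ that move $p$ and tend to the identity in the $C^1$ topology on a neighborhood of $p$. Then the restriction of $G$ to $J$ is metabelian.
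\end{prop}

\begin{proof}
By Sternberg's linearization theorem (see \cite{navas}), there is a $C^1$ diffeomorphism from $B$ to $\R$ that conjugates $h$ to $x\mapsto\lambda x$, where $\lambda=h'(p)$. We use it to identify $B$ with $\R$.

Fix $\delta>0$, and choose $k_n\to\infty$ with $\lambda^{-k_n}|v_n(0)|\in[\lambda\delta,\delta]$. The maps $h^{-k_n}v_nh^{k_n}$ have derivative tending to $1$ on compact sets. So a subsequence converges to a translation $T_s(x)=x+s$ with $0<|s|\le\delta$. The translations that are locally uniform limits of elements of $G$ form a closed group. Therefore every translation is such a limit.

Let $\Gamma$ be the set of $C^1$ diffeomorphisms between open intervals of $\R$ that are finite compositions of translations and restrictions of elements of $G$. Every element of $\Gamma$ is a locally uniform limit of elements of $G$. Hence a law $w$ of $G$, evaluated on elements of $\Gamma$, fixes every point at which it is defined.

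\vspace{0.2cm}
\noindent\emph{Claim. For every $\gamma\in\Gamma$, the function $X=1/\gamma'$ is a polynomial.}

Suppose not. Then $X$ is not a polynomial on some compact interval $U_0$ in the domain of $\gamma$. Let $U_1$ be a slightly larger compact interval in the domain.

Let $z_1,\dots,z_m$ be distinct points, and let $c_1,\dots,c_m$ be real numbers, not all zero. We first check that there are arbitrarily large $k$, and points $s\in U_1$, such that
\begin{equation}\label{eq indep}
\sum_ic_iX(\lambda^kz_i+s)\ne0.
\end{equation}
Otherwise the sum vanishes for all large $k$ and all $s\in U_1$. The same is then true, for $s\in U_0$, of each smoothing $\tilde X$ of $X$ by convolution with a kernel of small support. Let $j<m$ be least such that $\sum_ic_iz_i^j\neq0$; it exists by Vandermonde's determinant. Taylor's formula, as $k\to\infty$, gives $\tilde X^{(j)}=0$ on $U_0$. Passing to the limit, $X$ is a polynomial on $U_0$, a contradiction.

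For $A(x)=\lambda^kx+s$, consider the local flow
$$\theta_\varepsilon=A^{-1}\gamma^{-1}T_\varepsilon\gamma A\in\Gamma.$$
If $k$ is large and $\varepsilon$ is small, it is defined on any prescribed compact set. Its velocity at $\varepsilon=0$ is $Y(x)=\lambda^{-k}X(\lambda^kx+s)$.

Let $L$ be the length of $w$. We substitute for the variables of $w$ elements of $\Gamma$ that are defined near $[-L-1,L+1]$ and move its points by less than $1$. Put $x_0=0$, and let $x_i$ be the image of $0$ under the first $i$ letters of $w$ to be applied. We show by induction on $m\le L$ that the substitution can be chosen so that $x_0,\dots,x_m$ are distinct. For $m=0$, use identity maps.

Assume that $x_0,\dots,x_{m-1}$ are distinct and that $x_m=x_j$ with $j<m$. Let $g$ be the map substituted for the variable of the $m$-th letter. If the $i$-th letter is $g$, call $x_{i-1}$ its source; if it is $g^{-1}$, call $x_i$ its source. The source of the $m$-th letter is not the source of an earlier letter. Indeed, that letter would join the same two points, one of which is $x_{m-1}$. It would then be the $(m-1)$-th letter, and it would cancel the $m$-th.

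Replace $g$ by $g\theta_\varepsilon$. By the chain rule, the derivative of $x_m-x_j$ at $\varepsilon=0$ has the form $\sum_ic_iY(z_i)$. Here the $z_i$ are the distinct sources, the $c_i$ do not depend on $Y$, and the coefficient of the source of the $m$-th letter is non-zero. By (\ref{eq indep}), we can choose $\theta_\varepsilon$ so that this derivative is non-zero. For small $\varepsilon\ne0$, the points $x_0,\dots,x_m$ are then distinct.

For $m=L$ we get $x_L\ne x_0$, although $w$ is a law. This proves the claim.

\vspace{0.2cm}
Now let $g\in\Gamma$, and put $P=1/g'$ and $Q=1/(g^{-1})'$. Both are polynomials. The claim, applied to $g^{-1}T_sg$ on a slightly smaller interval, shows that $P(x)Q(g(x)+s)$ is a polynomial in $x$ for every small $s$. If $Q$ is constant, then $g$ is affine. Otherwise the function $y\mapsto y$ is a linear combination of the functions $y\mapsto Q(y+s)$ with $s$ small, so $Pg$ is a polynomial. In both cases $g$ is a rational function. The same holds for $g^{-1}$, so $g$ is a M\"obius transformation.

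The intervals $f^{-1}(B)=(f^{-1}(q),b)$, $f\in G$, are nested and cover $J$. The charts $f:f^{-1}(B)\to B=\R$ differ by M\"obius transformations. Hence the chart on $B$ extends to an injective map $J\to\R\mathrm{P}^1$, which is equivariant for an embedding of $G|_J$ in $\mathrm{PSL}_2(\R)$. A subgroup of $\mathrm{PSL}_2(\R)$ without non-abelian free subgroups is elementary, and hence metabelian.
\end{proof}

\noindent\textbf{Proof of Theorem A:} Let $G\subseteq\Diff^2_+([0,1])$ satisfy a law $w$ of length $L$. The group $G$ is torsion-free, so it is trivial if some variable has non-zero exponent sum in $w$. Otherwise $w^\flat$ is defined, and we will show that
\begin{equation}\label{eq main}
G''\text{ satisfies the law }w^\flat.
\end{equation}
Since $w^\flat$ has length at most $L-2$, the theorem for the interval then follows by induction on $L$.

A finite subset of $G''$ lies in the second derived subgroup of a finitely generated subgroup of $G$. So we may assume that $G$ is finitely generated. It suffices to prove (\ref{eq main}) on each orbital $J=(a,b)$ of $G$. By Proposition \ref{prop dominant}, there is $t\in G$ dominant at $b$. There are two cases.

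\begin{enumerate}
\item \emph{$G'$ has a global fixed point in $J$.}

The set $Z=\Fix(G')\cap J$ is closed in $J$ and $G$-invariant, and $G$ acts on it through an abelian quotient. So $\Fix(t)\cap Z$ is $G$-invariant. It does not accumulate at $b$, hence it is empty. If $t$ fixed a point of $J\setminus Z$, it would fix the next point of $Z$. Therefore $t>\id$ on $J$.

Take $z\in Z$. Each $u\in G'$ fixes all the points $t^n(z)$, so $t^{-1}\le u^k\le t$ on $J$ for all $k$. Lemma \ref{lem kopell}, applied at both ends, gives $t^{-n}ut^n\to\id$ on $J$ as $|n|\to\infty$. By Lemma \ref{lem short}, the restriction of $G'$ to $J$ satisfies $w^\flat$.

\item \emph{$G'$ has no global fixed point in $J$.}

We build a crossing, following \cite{GR}. The $G'$-orbits accumulate at both ends of $J$. So, after multiplying $t$ on the left by an element of $G'$, we may assume that $t$ moves some point of $J$ to the left. It is still dominant at $b$. Let $c$ be its largest fixed point in $J$, so that $t>\id$ on $(c,b)$.

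Choose $f\in G'$ with $f(c)>c$, and choose $y\in(f(c),b)$. For large $n$, the maps
$$\alpha=t^{-n},\qquad\beta=ft^{-n}$$
send $[c,y]$ onto disjoint subintervals of $[c,y]$. Both also lie below the identity on $[y,b)$. To see this for $\beta$, note that $\beta\le ft^{-1}<\id$ on some interval $[y',b)$ by dominance, while $\beta$ tends to $f(c)<y$ uniformly on $[y,y']$ as $n\to\infty$.

Next we find a hyperbolic fixed point, by the standard argument behind Sacksteder's theorem (see \cite{navas}). The images of $[c,y]$ under the $2^m$ positive words of length $m$ in $\alpha,\beta$ are disjoint, so their mean length is at most $2^{-m}$. Hence there is a sequence $\gamma_i\in\{\alpha,\beta\}$ with $\sum_m|\gamma_m\cdots\gamma_1([c,y])|<\infty$. Since $\log\alpha'$ and $\log\beta'$ are Lipschitz, these compositions have uniformly bounded distortion on $[c,y]$. For large $m$, the element $h=\gamma_m\cdots\gamma_1$ therefore satisfies $h'<1$ on $[c,y]$. It has a fixed point $p\in[c,y]$ with $h'(p)<1$, whose basin contains $[c,b)$. Also, $h^{-1}$ is dominant at $b$, since it lies in $G't^{mn}$.

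Now we use the other end of $J$. Let $s\in G$ be dominant at $a$, and let $(a,a')$ be the maximal interval starting at $a$ on which $s<\id$. Choose a point $z\in(a,a')$ in the $G$-orbit of $p$. By Lemma \ref{lem kopell}, for each $u\in G'$ the maps $s^{-n}us^n$ tend to the identity in the $C^1$ topology near $z$.

Suppose first that, for some $u\in G'$, infinitely many of these maps move $z$. Conjugating them by an element that takes $z$ to $p$, we obtain the hypothesis of Proposition \ref{prop flow}. Then $G''$ acts trivially on $J$, and (\ref{eq main}) holds on $J$.

It remains to treat the case in which each $u\in G'$ fixes $p_n=s^n(z)$ for all large $n$. Let $K$ be a finitely generated subgroup of $G'$, and take $n$ so large that $K$ fixes $p_n$. As $p_n$ lies in the orbit of $p$, there is a conjugate $t_n$ of $h^{-1}$ such that
$$t_n(p_n)=p_n,\qquad t_n'(p_n)>1,\qquad t_n>\id\ \text{ on }(p_n,b).$$
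Let $k\in K'$. Lemma \ref{lem kopell} applies to $t_n$ and $k$ at $b$, because $t_n$ is dominant there. It applies to $t_n^{-1}$ and $k$ at $p_n$, because $k'(p_n)=1$. Thus $t_n^{-j}kt_n^j\to\id$ on $(p_n,b)$ as $|j|\to\infty$. By Lemma \ref{lem short}, the restriction of $K'$ to $(p_n,b)$ satisfies $w^\flat$. Since $p_n\to a$, so does its restriction to $J$. Every finite subset of $G''$ lies in such a group $K'$, so (\ref{eq main}) holds on $J$.
\end{enumerate}

This proves the theorem for the interval. Finally, let $G\subseteq\Diff^2(S^1)$ satisfy $w$, and let $G_+$ be its orientation-preserving subgroup. By a theorem of Margulis \cite{margulis}, a group of circle homeomorphisms either contains a non-abelian free subgroup or preserves a probability measure. So $G_+$ preserves a probability measure $\nu$. The rotation number is then a homomorphism on $G_+$, and its kernel fixes the support of $\nu$ pointwise (see \cite{navas}). Cutting the circle at a point of the support embeds this kernel in $\Diff^2_+([0,1])$. It contains $G''$, so $G$ has derived length at most $L+2$. $\hfill\square$

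%---------------------------------
\section{Proof of Theorem B}

We use the following theorem of Razmyslov \cite{razmyslov}: groups of exponent $4$ need not be solvable. Finitely generated groups of exponent $4$ are finite, by Sanov's theorem. So for each $k\geq 1$ there is a finite $2$-group $Q_k$ of exponent $4$ and derived length at least $k$.

The next lemma is known for all finite solvable groups (see \cite{farkas}). We include the short proof in the case we need.

\begin{lem}\label{lem bieb}
Write $Q_k=E/R$, where $E$ is free of finite rank. Then $B_k=E/R'$ is finitely generated, virtually abelian, solvable and left-orderable. It satisfies the law $[x_1^4,x_2^4]$, and its derived length is at least $k$.
\end{lem}

\begin{proof}
The subgroup $R/R'$ is free abelian and normal, with quotient $Q_k$. This gives every assertion except left-orderability.

Choose a chain $E=E_0>E_1>\dots>E_n=R$ with each $E_{i+1}$ of index $2$ in $E_i$. Since $E_i$ is free, the map $E_i\to E_i/E_{i+1}=\Z/2\Z$ lifts to a homomorphism $\varphi_i:E_i\to\Z$. Its kernel contains $R'$ and is contained in $E_{i+1}$. Put $D_0=B_k$, and define inductively
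$$D_{i+1}=D_i\cap(\ker\varphi_i/R')\subseteq E_{i+1}/R'.$$
Then $D_{i+1}$ is normal in $D_i$, the quotient embeds in $\Z$, and $D_n\subseteq R/R'$ is free abelian. Extensions of left-orderable groups are left-orderable, so $B_k$ is left-orderable.
\end{proof}

To realize $B_k$ by diffeomorphisms we use Yoccoz's equivariant family, in the way that Farb and Franks \cite{FF} treat nilpotent groups (see also \cite{navas}).

\begin{lem}\label{lem C1}
Let $B$ be a left-orderable group of polynomial growth with a finite generating set $S$. Let $I$ be a compact interval and let $\varepsilon>0$. Then $B$ acts faithfully on $I$ by $C^1$ diffeomorphisms with derivative $1$ at the endpoints, in such a way that $|s'-1|<\varepsilon$ for all $s\in S$.
\end{lem}

\begin{proof}
Put $\ell_g=c(M+|g|)^{-d}$ for $g\in B$. Here $d$ is large enough for the sum $\sum_g\ell_g$ to converge, and $c$ is chosen so that this sum is $|I|$. Place disjoint open intervals $I_g$ of length $\ell_g$ in $I$, according to a left order of $B$. Let $m_g$ be the midpoint of $I_g$, and define $\phi_g:\R\to I_g$ by
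$$\phi_g(x)=m_g+\frac{\ell_g}{\pi}\arctan(\ell_gx).$$
Let $s\in B$ act on $I_g$ by $\phi_{sg}\phi_g^{-1}$. This preserves the order, and so extends to a faithful action by homeomorphisms of $I$. The derivative of $s$ at $\phi_g(x)$ is
$$\frac{\ell_{sg}^2}{\ell_g^2}\cdot\frac{1+\ell_g^2x^2}{1+\ell_{sg}^2x^2}.$$
It lies between $1$ and $(\ell_{sg}/\ell_g)^2$, and it tends to $1$ at both ends of $I_g$. Also, $\ell_{sg}/\ell_g\to1$ as $|g|\to\infty$. Hence this derivative, extended by $1$ outside the intervals $I_g$, is a continuous positive function on $I$. The intervals $I_g$ have full measure, so $s$ is a primitive of this function and is a $C^1$ diffeomorphism. For $s\in S$, the ratio $\ell_{sg}/\ell_g$ lies between $(1+1/M)^{-d}$ and $(1+1/M)^d$. It suffices to take $M$ large.
\end{proof}

\noindent\textbf{Proof of Theorem B:} Let $I=[1/4,1/2]$, and choose disjoint compact intervals $I_k\subset I$, $k\ge1$. Let $B_k$ act on $I_k$ as in Lemma \ref{lem C1}, with $\varepsilon=1/k$, and trivially elsewhere. List the generators of $B_1,B_2,\dots$ in order as $a_0,a_1,\dots$. These are $C^1$ diffeomorphisms of $I$ with derivative $1$ at the endpoints, and $a_j'\to1$ uniformly. They generate the group $H=\bigoplus_kB_k$, which satisfies $[x_1^4,x_2^4]$.

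We pass to two generators as in the Neumanns' embedding theorem \cite{NN}. Let $t$ be a smooth diffeomorphism of $[0,1]$ without interior fixed points such that $t(x)=x/2$ on $[0,1/2]$. Define $f=t^ja_jt^{-j}$ on $t^j(I)$ for $j\ge0$, and let $f$ be the identity elsewhere. The map $t^j$ is affine on $I$ for $j\ge0$, so $f'(x)\to1$ as $x\to0$. Hence $f\in\Diff^1_+([0,1])$.

Let $G=\langle t,f\rangle$, and let $N$ be the normal subgroup generated by the elements $t^{-j}ft^j$, $j\in\Z$. The quotient $G/N$ is cyclic, so $G'\subseteq N$. The group $N$ preserves each interval $t^j(I)$, $j\in\Z$, and acts on it as a conjugate of $H$. These intervals cover $(0,1)$, so $N$ satisfies $[x_1^4,x_2^4]$. Therefore $G$ satisfies $\big[[x_1,x_2]^4,[x_3,x_4]^4\big]$.

Suppose that $G$ had a solvable normal subgroup of derived length $d$ and finite index $m$. Then every solvable subquotient of $G$ would have derived length at most $d+m$. But $N$ maps onto $H$ by restriction to $I$, so every $B_k$ is a subquotient of $G$. This contradicts Lemma \ref{lem bieb}. $\hfill\square$

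\end{document}
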